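\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ot}{\otimes}
\newcommand{\uw}{\underline{w}}
\newcommand{\uu}{\underline{u}}
\newcommand{\ux}{\underline{x}}
\newcommand{\uy}{\underline{y}}
\newcommand{\us}{\underline{s}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\triv}{\mathbf{1}}
\newcommand{\Fund}{\mathbf{Fund}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hom}{Hom}
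\DeclareMathOperator{\Sing}{Sing}

\title{Triple clasp formulas for all simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every simple Lie algebra we give a recursion, with all coefficients in closed form, for the projector onto the highest summand of a tensor product of fundamental representations of the quantum group. We deduce the clasp conjecture in all types. We also write the determinant of the trihedron coefficients of any three irreducible representations as an explicit product of quantum integers, which proves Kuperberg's roundness conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{History of Clasp Formulas}

Let $\g$ be a simple Lie algebra, and let $\Fund(\g)$ be the category of tensor products of fundamental representations of $U_q(\g)$. A word $\uw$ in the fundamental weights, with sum $\lambda$, determines an object $V(\uw)$ which contains the irreducible module $V(\lambda)$ exactly once. The projector $C_{\uw}$ onto this summand is called a \emph{clasp} \cite{Ku}. For $\mathfrak{sl}_2$ the clasps are the Jones--Wenzl projectors \cite{Jo}, and Wenzl's recursion \cite{We} builds them from a cup, a cap and the scalars $[n-1]/[n]$.

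This recursion has been extended one type at a time. Ohtsuki and Yamada \cite{OY} and Kim \cite{Kim07} treated $\mathfrak{sl}_3$. Elias \cite{El} introduced light ladders and triple clasp expansions for $\mathfrak{sl}_n$ and conjectured the coefficients, and Martin and Spencer \cite{MS} proved his conjecture using skew Howe duality. Bodish \cite{Bo} treated $C_2$, and Bodish and Wu \cite{BW} treated $G_2$. In these two papers the coefficients are found by solving recursions derived from Kuperberg's web relations, with a computer verification in type $G_2$. There are also formulas in the crystal limit \cite{AHT}. To our knowledge, the coefficients for generic $q$ have not been determined outside types $A_n$, $C_2$ and $G_2$.

We give one formula for all types. Fix a reduced expression $w_0=s_{i_N}\cdots s_{i_1}$ for the longest element of the Weyl group $W$, and list the positive roots as $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. On vectors of weight $\xi$, with $m=(\alpha_i^\vee,\xi)$, put
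\begin{equation}\label{eq:R}
R_i(y)=\sum_{j\ge0}(-1)^j\frac{[y]_{\alpha_i}}{[y+j]_{\alpha_i}}\,F_i^{(m+j)}E_i^{(j)}.
\end{equation}
Write $S$ for the Shapovalov form of an irreducible module. Write $\sigma$ for the linear map which sends its lowest weight vector to its highest weight vector and satisfies $\sigma E_i=F_{i^*}\sigma$, where $\alpha_{i^*}=-w_0\alpha_i$. To each canonical basis vector $b$ of a fundamental representation we attach one morphism of $\Fund(\g)$. Adding identity strands and reordering turns it into an elementary light ladder ${}^bELL$. The ladders and the duality $\D$ are defined in Section \ref{sec:setup}.

\begin{thm}\label{thm:main}
Let $\g$ be any simple Lie algebra, $\uw$ a word of weight $\lambda$, and $\varpi$ a fundamental weight. Then
\[
C_{\uw\varpi}=C_{\uw}\ot\id-\sum_{\mu\ne\varpi}\sum_{b,b'}\tau_{\lambda,\varpi}^{\mu}(b,b')\,
(C_{\uw}\ot\id)\circ\D({}^{b}ELL)\circ C_{\uu_{\lambda+\mu}}\circ{}^{b'}ELL\circ(C_{\uw}\ot\id).
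\]
Here $\uu_{\lambda+\mu}$ is a word of weight $\lambda+\mu$, and $b,b'$ run over the canonical basis vectors of $V(\varpi)$ of weight $\mu$ with $\varepsilon_i\le(\alpha_i^\vee,\lambda)$ for all $i$. The coefficients are
\begin{equation}\label{eq:tau}
\tau_{\lambda,\varpi}^{\mu}(b,b')=(-1)^{\hgt(\varpi-\mu)}\,S\big(\sigma R_{i_N}(y_N)\cdots R_{i_1}(y_1)\,b,\ b'\big),
\qquad y_k=(\beta_k^\vee,\lambda+\mu+\rho).
\end{equation}
\end{thm}

Formula \eqref{eq:tau} is evaluated inside the fixed module $V(\varpi)$, and $\lambda$ enters only through the positive integers $y_k$. It covers weight spaces of any dimension, and it needs no modification when $\lambda$ is near a wall. We prove it with $\varpi$ replaced by an arbitrary dominant weight (Theorem \ref{thm:inverse}). The theorem is an identity in $\Fund(\g)$. It does not require a presentation of this category by webs, and it does not supply one.

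\subsection{Connection to the Clasp Conjecture}

The matrix $\tau_{\lambda,\varpi}^\mu$ is inverse to the \emph{local intersection form} $\kappa_{\lambda,\varpi}^\mu$. The extension of Elias's conjecture to all types, \cite[Conjecture 3.8]{Bo} and \cite[Section 1.2]{BW}, asks for ladders for which the following formula holds up to sign.

\begin{thm}\label{thm:conj}
For every $\g$, if $\mu\in W\varpi$ and $\lambda$, $\lambda+\mu$ are dominant, then
\[
\kappa_{\lambda,\varpi}^{\mu}=\prod_{\alpha\in\Phi_\mu}\frac{[(\alpha^\vee,\lambda+\rho)]_\alpha}{[(\alpha^\vee,\lambda+\mu+\rho)]_\alpha},
\qquad \Phi_\mu=\{\alpha>0:(\alpha^\vee,\mu)<0\}.
\]
\end{thm}

The set $\Phi_\mu$ is the inversion set of the shortest element of $W$ which makes $\mu$ dominant. Bodish and Wu also ask for a version for non-extremal $\mu$. Corollary \ref{cor:product} gives one for all weights of multiplicity one, and Corollary \ref{cor:detkappa} gives $\det\kappa_{\lambda,\varpi}^\mu$ in all cases. We do not determine the individual elementary divisors.

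\subsection{Roundness of the determinant of trihedron coefficients}

For $M=V(\lambda_1)\ot V(\lambda_2)\ot V(\lambda_3)$, composition pairs $\Hom(M,\triv)$ with $\Hom(\triv,M)$. Let $M_\theta$ be the matrix of this pairing in the dual canonical bases. Kuperberg conjectured that $\det M_\theta$ is \emph{$q$-round}, that is, a quotient of products of quantum integers; see \cite[Section 1.3]{BW}. This is known for $\mathfrak{sl}_2$ \cite{MV}. There is supporting evidence for $\mathfrak{sl}_3$ \cite{Kim06}, and in rank two when one weight is fundamental \cite{BW}.

\begin{thm}\label{thm:round}
For every $\g$ and all dominant $\lambda_1,\lambda_2,\lambda_3$,
\[
\det M_\theta=\pm\prod_{\alpha>0}\prod_{n\ge1}[n]_\alpha^{\,e(\alpha,n)},
\]
where $e(\alpha,n)$ is the signed sum of at most five tensor product multiplicities given by \eqref{eq:e} with $\gamma=0$. In particular, Kuperberg's conjecture is true.
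\end{thm}

\subsection{Extremal projectors and sum formulas}

Our methods come from outside the literature on webs. The operators \eqref{eq:R} are a normalization of the dynamical Weyl group of Tarasov--Varchenko and Etingof--Varchenko \cite{TV,EV}. Single-sum expressions of this kind appear in \cite{DF}. Mudrov \cite{Mu}, extending the case of Verma modules in \cite{EV}, showed that the contravariant form on the singular vectors of a tensor product is inverted by a shift of the extremal projector of \cite{AST}. Proposition \ref{prop:key} is a version of that principle, which we do not claim as new. We give a direct proof, without root vectors, because the clasp formula depends on the exact normalization. What we add is the uniform construction of the ladders and the exact formula \eqref{eq:tau} for their coefficients. The product in Corollary \ref{cor:product} has antecedents for Verma modules in \cite{Ja74,EV}.

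Theorem \ref{thm:round} uses Jantzen's determinant formula for Weyl modules \cite{Ja77}, in the quantum form due to Andersen and Kulkarni \cite{AK}. The idea of computing a Gram determinant on a tensor product in two ways is also Jantzen's \cite{Ja74}. A related use of the sum formula, to compute first moments of filtrations attached to KZ motives, appears in recent work of Belkale and Fakhruddin \cite{BF}.

\subsection{Structure of the Paper}

Section \ref{sec:setup} constructs the ladders and records the basic properties of the operators $R_i(y)$. Section \ref{sec:formula} states the formula for the inverse of the local intersection form, deduces Theorem \ref{thm:conj}, and then proves the formula and Theorem \ref{thm:main}. Section \ref{sec:det} follows the same order for determinants and Theorem \ref{thm:round}.

\section{Clasps and Ladders for $\g$}\label{sec:setup}

\subsection{Contravariant forms}

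We work over $\mathbb{Q}(q)$, ordered so that $q$ exceeds every rational number, and put $\A=\mathbb{Z}[q,q^{-1}]$. Short roots have $(\alpha,\alpha)=2$. Put $q_\alpha=q^{(\alpha,\alpha)/2}$ and $[n]_\alpha=(q_\alpha^n-q_\alpha^{-n})/(q_\alpha-q_\alpha^{-1})$. Since $[n]_\alpha=[dn]/[d]$ for $d=(\alpha,\alpha)/2$, these numbers are $q$-round. We write $w\cdot\xi=w(\xi+\rho)-\rho$, and $\hgt$ for the height.

Let $U=U_q(\g)$. All modules are of type $\mathbf1$, so $K_i$ acts in weight $\mu$ by $q^{(\alpha_i,\mu)}$. Divided powers with negative exponent are zero. We use the coproduct of \cite{Lu}:
\begin{equation}\label{eq:cop}
\Delta E_i=E_i\ot1+K_i\ot E_i,\qquad
\Delta F_i^{(n)}=\sum_{a+c=n}q_{\alpha_i}^{-ac}\,F_i^{(a)}\ot K_i^{-a}F_i^{(c)}.
\end{equation}
Let $U_\A$ be the $\A$-algebra generated by the divided powers and the $K_i^{\pm1}$. Let $U_i$ be the subalgebra of $U$ generated by $E_i,F_i,K_i^{\pm1}$. In statements about a single $U_i$ we drop the index, write $q$ for $q_{\alpha_i}$, and call $(\alpha_i^\vee,\mu)$ the weight.

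The Shapovalov form $S$ on $V(\nu)$ is the symmetric form with orthogonal weight spaces such that $S(v_\nu,v_\nu)=1$ and $S(E_iv,v')=S(v,F_iv')$. The bar involution of $V(\nu)$ inverts $q$, fixes $v_\nu$ and commutes with all $E_i,F_i$. It satisfies $S(\bar v,\bar v')=\overline{S(v,v')}$. For a weight $\mu$ of $V(\nu)$ put
\begin{equation}\label{eq:h}
h(\mu)=\tfrac12(\nu,\nu+2\rho)-\tfrac12(\mu,\mu+2\rho),\qquad\text{so that}\qquad h(\mu-\alpha_i)=h(\mu)+(\alpha_i,\mu).
\end{equation}
Define $\langle v,v'\rangle=q^{-h(\mu)}S(v,v')$ on $V(\nu)_\mu$. For this form $K_i$ is self-adjoint and the adjoint of $F_i$ is $K_i^{-1}E_i$. By \eqref{eq:cop}, the same holds for the product form on any tensor product $M$ of irreducible modules. So the adjoint $\D(f)$ of a morphism $f$ is a morphism, and $\D$ is a duality with $\D(f\ot f')=\D(f)\ot\D(f')$.

These forms are positive definite, by (B2) below. Let $\Sing_\gamma M$ be the space of vectors of weight $\gamma$ killed by all $E_i$. Its orthogonal complement in $M_\gamma$ is $(\sum_iF_iM)_\gamma$. We write $P:M_\gamma\to\Sing_\gamma M$ for the orthogonal projection.

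\subsection{Canonical bases and leading terms}

We use the following standard properties of the canonical basis $B(\nu)$ of $V(\nu)$; see \cite{Ka} and \cite[Chapters 14, 19, 20]{Lu}. Put $\varepsilon(b)=\sum_i\varepsilon_i(b)\varpi_i$, where the $\varepsilon_i$ are the crystal string lengths, and
\[
B_\lambda(\nu)_\mu=\{b\in B(\nu)_\mu:\lambda-\varepsilon(b)\text{ is dominant}\}.
\]
\begin{itemize}
\item[(B1)] $B(\nu)$ is an $\A$-basis of $\Lambda(\nu)=U_\A v_\nu=U_\A^-v_\nu$, made of bar-invariant weight vectors. It contains the extremal vectors $v_{w\nu}$ obtained from $v_\nu$ by maximal divided powers. These satisfy $S(v_{w\nu},v_{w\nu})=1$, and each generates $\Lambda(\nu)$ over $U_\A$.
\item[(B2)] After multiplication by a power of $q$, the Gram matrix of $B(\nu)_\mu$ has entries in $\delta_{bb'}+q^{-1}\mathbb{Z}[q^{-1}]$.
\item[(B3)] $F_i^nV(\nu)$ is spanned by the $b$ with $\varepsilon_i(b)\ge n$.
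\item[(B4)] The weight $\varepsilon(b)+\wt b$ is dominant, and $\dim\Sing_{\lambda+\mu}(V(\lambda)\ot V(\nu))=|B_\lambda(\nu)_\mu|$.
\end{itemize}
Let $\{b^*\}$ be the basis dual to $B(\nu)$ under $S$. The \emph{leading term} map $\pi:V(\lambda)\ot V(\nu)\to V(\nu)$ is $x\ot v\mapsto\langle v_\lambda,x\rangle v$. The next two lemmas are well known.

\begin{lemma}\label{lem:sing}
Let $Z$ be the Verma module or the irreducible module for $U_i$, with highest weight vector $z$ of weight $l\ge0$, and let $V$ be finite dimensional. If $u=\sum_jF^{(j)}z\ot v_j\in Z\ot V$ is killed by $E$, then $E^{l+1}v_0=0$ and
\[
v_j=(-1)^jq^{j(l-j+1)}\qb{l}{j}^{-1}E^{(j)}v_0\qquad(0\le j\le l).
\]
\end{lemma}
\begin{proof}
For $0\le j\le l$, the coefficient of $F^{(j)}z$ in $Eu$ is $[l-j]v_{j+1}+q^{l-2j}Ev_j$.
\end{proof}

\begin{lemma}\label{lem:lead}
\textup{(a)} $\Lambda(\lambda)\ot\Lambda(\nu)=U_\A^-(v_\lambda\ot\Lambda(\nu))$.

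\textup{(b)} $\Sing_{\lambda+\mu}(V(\lambda)\ot V(\nu))$ has a unique basis $\{u_b:b\in B_\lambda(\nu)_\mu\}$ with $\pi(u_b)=b^*$.
\end{lemma}
\begin{proof}
If $x\ot\Lambda(\nu)$ lies in the right side of (a), then so does $F_i^{(n)}x\ot\Lambda(\nu)$, by \eqref{eq:cop} and induction on $n$. This gives (a).

By (a), a singular vector $u$ with $\pi(u)=0$ is orthogonal to everything. So $\pi$ is injective on singular vectors. Projecting the first factor orthogonally to $U_iv_\lambda$ and using Lemma \ref{lem:sing} shows that $\pi(u)$ is killed by $E_i^{(\alpha_i^\vee,\lambda)+1}$. By (B3), $\pi(u)$ lies in the span of the $b^*$ with $b\in B_\lambda(\nu)_\mu$. The dimensions agree by (B4).
\end{proof}

\begin{defn}
The \textbf{local intersection form} $\kappa_{\lambda,\nu}^\mu$ is the matrix $(\langle u_b,u_{b'}\rangle)$ indexed by $B_\lambda(\nu)_\mu$.
\end{defn}

Lemma \ref{lem:LL} shows that this agrees with the usual definition by ladders.

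\subsection{Clasps and neutral maps}

Let $\uw$ be a word of weight $\lambda$, and let $v_{\uw}\in V(\uw)$ be the tensor product of the highest weight vectors. We identify $V(\lambda)$ isometrically with $Uv_{\uw}$ by $v_\lambda\mapsto v_{\uw}$. The clasp $C_{\uw}$ is the orthogonal projection onto this submodule, so $\D(C_{\uw})=C_{\uw}$.

For each $i\ne j$ fix a morphism $V(\varpi_i\varpi_j)\to V(\varpi_j\varpi_i)$ sending $v_{\varpi_i\varpi_j}$ to $v_{\varpi_j\varpi_i}$. For words $\ux,\uy$ of equal weight, composing these gives a \textbf{neutral map} $\mathsf H_{\ux}^{\uy}$, which sends $v_{\ux}$ to $v_{\uy}$. We also fix a word $\uu_\gamma$ of each dominant weight $\gamma$.

\subsection{Elementary Light Ladders}

For $b\in B(\varpi)_\mu$ put $\ux_b=\uu_{\varepsilon(b)}$ and $\uy_b=\uu_{\varepsilon(b)+\mu}$. Choose a morphism $L_b:V(\ux_b)\ot V(\varpi)\to V(\uy_b)$ with
\begin{equation}\label{eq:L}
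L_b(v_{\ux_b}\ot v)=\langle b^*,v\rangle\,v_{\uy_b}\qquad\text{for }v\in V(\varpi)_\mu.
\end{equation}
One exists by Lemma \ref{lem:lead} with $\lambda=\varepsilon(b)$: take the adjoint of a morphism sending $v_{\uy_b}$ to $u_b$. For each $\g$ this is a finite list of morphisms.

\begin{defn}
Let $\uw$ have weight $\lambda$, let $b\in B_\lambda(\varpi)_\mu$, and put $\us=\uu_{\lambda-\varepsilon(b)}$. The \textbf{elementary light ladder} and the \textbf{clasped light ladder} are
\[
{}^bELL=\mathsf H_{\us\,\uy_b}^{\uu_{\lambda+\mu}}\circ(\id_{\us}\ot L_b)\circ(\mathsf H_{\uw}^{\us\,\ux_b}\ot\id),\qquad
{}^bLL=C_{\uu_{\lambda+\mu}}\circ{}^bELL\circ(C_{\uw}\ot\id).
\]
\end{defn}

This follows the pattern of \cite{El,BW}, with $L_b$ in place of a chosen web.

\begin{lemma}\label{lem:LL}
We have $\D({}^bLL)(v_{\lambda+\mu})=u_b$. Hence ${}^bLL\circ\D({}^{b'}LL)=\kappa_{\lambda,\varpi}^\mu(b,b')\,C_{\uu_{\lambda+\mu}}$.
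\end{lemma}
\begin{proof}
By \eqref{eq:L}, ${}^bLL(v_\lambda\ot v)=\langle b^*,v\rangle v_{\lambda+\mu}$ for $v$ of weight $\mu$. So $\D({}^bLL)(v_{\lambda+\mu})$ is a singular vector of $V(\lambda)\ot V(\varpi)$ with leading term $b^*$. The composite is a multiple of the clasp by Schur's lemma, and evaluating it on $v_{\lambda+\mu}$ shows that the multiple is $\langle u_b,u_{b'}\rangle$.
\end{proof}

\begin{rmk}\label{rmk:other}
Let $L:V(\ux)\ot V(\varpi)\to V(\uy)$ be any morphism, for instance a web, and let $\sum a_bb^*$ be the leading term of $(C_{\ux}\ot\id)\D(L)v_{\uy}$. By the same proof, the clasped ladder built from $L$ and our neutral maps is $\sum a_b\,{}^bLL$ whenever it is defined. So other choices of the $L_b$, or of the morphisms in the opposite direction, change $\kappa$ only by matrices independent of $\lambda$.
\end{rmk}

\subsection{Reflection operators}

On a finite dimensional module, $R_i(y)$ is a rational function of $q_{\alpha_i}^y$ which maps weight $\xi$ to weight $s_i\xi$. Its value at $q_{\alpha_i}^y=0$ is
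\[
T_i=\sum_{j\ge0}(-q_{\alpha_i})^jF_i^{(m+j)}E_i^{(j)}.
\]
Put $w_k=s_{i_k}\cdots s_{i_1}$ for $1\le k\le N$, so that $w_N$ is the longest element. In an expression $w_{k-1}$ with $k=1$ we mean the identity. For a weight $\zeta$ put
\[
R(\zeta)=R_{i_N}\big((\beta_N^\vee,\zeta)\big)\cdots R_{i_1}\big((\beta_1^\vee,\zeta)\big),\qquad T=T_{i_N}\cdots T_{i_1}.
\]

\begin{lemma}\label{lem:eigen}
In a finite dimensional $U_i$-module, let $\eta$ have weight $m+2k$ with $E\eta=0$, where $k\ge0$ and $m+k\ge0$. Then
\[
R_i(y)F^{(k)}\eta=(-1)^k\prod_{j=1}^k\frac{[y-m-j]}{[y+j]}\,F^{(m+k)}\eta,\qquad
T_iF^{(k)}\eta=(-1)^kq^{k(m+k+1)}F^{(m+k)}\eta.
\]
\end{lemma}
\begin{proof}
For $0\le j\le k$ we have
\[
F^{(m+j)}E^{(j)}F^{(k)}\eta=a_jF^{(m+k)}\eta,\qquad a_j=\frac{\prod_{r=1}^k[m+j+r]}{[j]!\,[k-j]!},
\]
where both sides vanish if $m+j<0$. So the first formula amounts to
\[
\sum_{j=0}^k(-1)^ja_j\prod_{0\le r\le k,\ r\ne j}[y+r]=(-1)^k\prod_{r=1}^k[y-m-r].
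\]
After multiplication by $q^{ky}$, both sides are polynomials of degree at most $k$ in $q^{2y}$. At $y=-j$, for $0\le j\le k$, both sides of the display equal $\prod_{r=1}^k[m+j+r]$. Hence they agree. Setting $q^y=0$ in the first formula gives the second.
\end{proof}

\begin{lemma}\label{lem:sigma}
There is a unique linear map $\sigma$ of $V(\nu)$ with $\sigma(v_{w_0\nu})=v_\nu$ and $\sigma E_i=F_{i^*}\sigma$. It commutes with the bar involution, and $\sigma T=(-1)^{\hgt(\nu-\mu)}q^{h(\mu)}$ on $V(\nu)_\mu$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:eigen} and \cite[5.2.2]{Lu}, $T_i$ is Lusztig's operator $T'_{i,1}$. These operators are invertible, satisfy the braid relations, and satisfy $T_wF_i=F_jT_w$ whenever $w\alpha_i=\alpha_j$; see \cite[Chapters 37, 39]{Lu} and \cite[8.20]{Ja96}. Lemma \ref{lem:eigen} also gives $T_jF_j=-E_jK_j^{-1}T_j$. Writing $T=T_{i^*}T_{s_{i^*}w_0}$, we get
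\[
TF_iv=-q^{(\alpha_i,\mu)}E_{i^*}Tv\qquad\text{for }v\in V(\nu)_\mu.
\]
Also $Tv_\nu=v_{w_0\nu}$. By \eqref{eq:h}, the map $\sigma$ defined by the stated formula for $\sigma T$ has the two required properties. Uniqueness and compatibility with the bar involution follow from $V(\nu)=U^+v_{w_0\nu}$.
\end{proof}

\section{Triple Clasp Formula}\label{sec:formula}

\subsection{Formulas}

\begin{thm}\label{thm:inverse}
Let $\lambda$, $\nu$ and $\lambda+\mu$ be dominant. The inverse of $\kappa_{\lambda,\nu}^\mu$ is the matrix
\[
\tau_{\lambda,\nu}^\mu(b,b')=(-1)^{\hgt(\nu-\mu)}S\big(\sigma R(\lambda+\mu+\rho)\,b,\ b'\big),\qquad b,b'\in B_\lambda(\nu)_\mu.
\]
In particular, the entries of $\kappa_{\lambda,\nu}^\mu$ are invariant under $q\mapsto q^{-1}$.
\end{thm}

The proof is in Section \ref{sec:proof}. We first derive its consequences.

\subsection{Verifying the clasp conjecture}

\begin{cor}\label{cor:product}
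Suppose $B_\lambda(\nu)_\mu=B(\nu)_\mu\neq\emptyset$. Put $r(\alpha,j)=\min(\dim V(\nu)_\mu,\dim V(\nu)_{\mu+j\alpha})$. Then
\[
\det\kappa_{\lambda,\nu}^\mu=\frac1{\det\big(S(b,b')\big)_{b,b'\in B(\nu)_\mu}}\prod_{\alpha>0}\prod_{j\ge1}
\left(\frac{[(\alpha^\vee,\lambda+\mu+\rho)+j]_\alpha}{[(\alpha^\vee,\lambda+\rho)-j]_\alpha}\right)^{r(\alpha,j)},
\]
where factors with exponent zero are omitted. If $\dim V(\nu)_\mu=1$, this gives $\kappa_{\lambda,\nu}^\mu$ whenever $V(\lambda+\mu)$ occurs in $V(\lambda)\ot V(\nu)$.
\end{cor}
\begin{proof}
By Theorem \ref{thm:inverse} and Lemma \ref{lem:sigma}, up to a power of $q$,
\[
\det\tau_{\lambda,\nu}^\mu=\det\big(S(b,b')\big)\prod_{k=1}^N\det\big(T_{i_k}^{-1}R_{i_k}(y_k)\text{ on }V(\nu)_{w_{k-1}\mu}\big),
\]
with $y_k$ as in \eqref{eq:tau}. Lemma \ref{lem:eigen} diagonalizes the $k$th operator, with $m=(\beta_k^\vee,\mu)$ and $y_k-m=(\beta_k^\vee,\lambda+\rho)$. The factor $[y_k-m-j]/[y_k+j]$ occurs once for each irreducible $U_{i_k}$-summand containing both weights $w_{k-1}\mu$ and $w_{k-1}\mu+j\alpha_{i_k}$. Weight multiplicities are $W$-invariant, so there are $r(\beta_k,j)$ such summands. This proves the formula up to a power of $q$. Both sides are invariant under $q\mapsto q^{-1}$, so that power is $1$.
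\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
The only basis vector of weight $\mu$ is $b=v_\mu$. It has $S(b,b)=1$ and $\varepsilon_i(b)=\max(0,-(\alpha_i^\vee,\mu))$, so it lies in $B_\lambda(\varpi)_\mu$. For $j\ge1$, the weight $\mu+j\alpha$ occurs in $V(\varpi)$ exactly when $j\le k:=-(\alpha^\vee,\mu)$. So only roots in $\Phi_\mu$ contribute to Corollary \ref{cor:product}. With $y=(\alpha^\vee,\lambda+\mu+\rho)$, the contribution of $\alpha$ is
\[
\prod_{j=1}^k\frac{[y+j]_\alpha}{[y+k-j]_\alpha}=\frac{[y+k]_\alpha}{[y]_\alpha}.\qedhere
\]
\end{proof}

\begin{example}
In type $G_2$, let $\lambda=a_1\varpi_1+a_2\varpi_2$ and $x_\alpha=(\alpha^\vee,\lambda+\rho)$. In $V(\varpi_2)$, the Shapovalov determinants in weights $\varpi_1$ and $0$ are $[3]$ and $[3]([2][2]_{\alpha_2}-[3])$. Corollary \ref{cor:product} gives
\[
\kappa_{\lambda,\varpi_2}^{\varpi_1}=\frac{[a_1+3][a_1+3a_2+6]}{[3][a_1][a_1+3a_2+3]},\qquad
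\det\kappa_{\lambda,\varpi_2}^{0}=\frac{[4][6]}{[2][3][12]}\prod_{\alpha>0}\frac{[x_\alpha+1]_\alpha}{[x_\alpha-1]_\alpha}
\]
for $a_1,a_2\ge1$. These agree with the values in \cite[Section 3.1]{BW}.
\end{example}

\begin{example}
In type $E_8$, let $V(\varpi)$ be the adjoint representation. Its zero weight space has canonical basis $b_i=F_iv_{\alpha_i}$, with $\varepsilon(b_i)=\varpi_i$ and $\sigma b_i=b_i$. The value $S(b_i,b_j)$ is $[2]$ if $i=j$, is $1$ if $i$ and $j$ are adjacent, and is $0$ otherwise. On this space
\[
R_i(y)v=v-\frac{[y]}{[y+1]}S(b_i,v)\,b_i.
\]
So the zero weight coefficients of Theorem \ref{thm:main} are read off from a product of $120$ such $8\times8$ matrices. For regular dominant $\lambda$,
\[
\det\kappa_{\lambda,\varpi}^0=\frac{[6][10][15]}{[2][3][5][30]}\prod_{\alpha>0}\frac{[(\alpha^\vee,\lambda+\rho)+1]}{[(\alpha^\vee,\lambda+\rho)-1]}.
\]
\end{example}

\subsection{Proof of Triple Clasp Formula}\label{sec:proof}

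The plan is to apply $R(\lambda+\mu+\rho)$ to $v_\lambda\ot v$ and to compute the coefficient of $v_{w_0\lambda}$ in two ways. We begin in rank one.

\begin{lemma}\label{lem:rankone}
Let $Z,z,l,V$ be as in Lemma \ref{lem:sing}, and let $\pi^{(n)}:Z\ot V\to V$ take the coefficient of $F^{(n)}z$. Let $v\in V$ have weight $m$. In \textup{(b)} and \textup{(c)}, let $u\in Z\ot V$ have weight $l+m\ge0$, with $Eu=0$ and $\pi^{(0)}u=v$.
\begin{itemize}
\item[\textup{(a)}] If $Z$ is irreducible, then $\pi^{(l)}R_i(y)(z\ot v)=R_i(y)v$.
\item[\textup{(b)}] If $Z$ is irreducible, then $\pi^{(l)}F^{(l+m)}u=T_iv$.
\item[\textup{(c)}] If $Z$ is a Verma module and $V$ has no weight $m+2j$ with $j>l$, then $\pi^{(l+1)}F^{(l+m+1)}u=R_i(-l-1)v$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $n=l$ in (a) and (b), and $n=l+1$ in (c). For $v'$ of weight $m+2j$ and $0\le a\le n$, formula \eqref{eq:cop} gives
\[
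\pi^{(n)}F^{(n-a+m+j)}(F^{(a)}z\ot v')=q^{-(n-a)j}\qb{n}{a}F^{(m+j)}v'.
\]
Since $E^{(j)}(z\ot v)=q^{lj}z\ot E^{(j)}v$, the case $a=0$ proves (a) term by term. The case $a=j$ and Lemma \ref{lem:sing} give
\[
\pi^{(n)}F^{(n+m)}u=\sum_{j=0}^l(-1)^jq^{j(l+1-n)}\qb{n}{j}\qb{l}{j}^{-1}F^{(m+j)}E^{(j)}v.
\]
The coefficient is $(-q)^j$ for $n=l$, and $(-1)^j[l+1]/[l+1-j]$ for $n=l+1$. As $E^{l+1}v=0$, this proves (b) and (c).
\end{proof}

The next lemma and its proof are those of \cite[Section 4.1]{EV}, adapted to our normalization.

\begin{lemma}\label{lem:braid}
On a finite dimensional module, $R(\zeta)$ does not depend on the reduced expression for $w_0$.
\end{lemma}
\begin{proof}
We may work on $V_\mu$, where $V=V(\nu)$. The entries of $R(\zeta)$ are rational in the $q^{(\alpha_j,\zeta)}$. So it suffices to treat $\zeta=-\lambda-\rho$ with all $(\alpha_j^\vee,\lambda)$ sufficiently large. Let $M_0$ be the Verma module with highest weight vector $z_0$ of weight $\lambda$. It agrees with $V(\lambda)$ in all weights $\lambda-\beta$ with $\beta$ a difference of weights of $V$. By Lemma \ref{lem:lead}, any $v_0\in V_\mu$ is therefore the leading term of a singular vector $u_0\in M_0\ot V$ of weight $\lambda+\mu$.

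Put $n_k=(\beta_k^\vee,\lambda+\rho)$ and $m_k=(\beta_k^\vee,\mu)$, and define singular vectors
\[
z_k=F_{i_k}^{(n_k)}z_{k-1},\qquad u_k=F_{i_k}^{(n_k+m_k)}u_{k-1}.
\]
Let $M_k=Uz_k$, which is a Verma module. We claim that $u_k\in M_k\ot V$, and that the coefficient $v_k$ of $z_k$ in $u_k$ is $R_{i_k}(-n_k)v_{k-1}$.

Assume $u_{k-1}\in M_{k-1}\ot V$, and put $i=i_k$. By the Serre relations, $F_i$ is locally nilpotent on $M_{k-1}/M_k$. So $(M_{k-1}/M_k)\ot V$ is a sum of finite dimensional $U_i$-modules. The image of $u_{k-1}$ there is killed by $E_i$ and has weight $n_k+m_k-1$, so the image of $u_k$ is zero. This is the first claim. For the second, project $M_{k-1}$ to $U_iz_{k-1}$ along the remaining weight spaces. This projection is $U_i$-linear, and Lemma \ref{lem:rankone}(c) applies with $l=n_k-1$.

Thus $R(-\lambda-\rho)v_0$ is the coefficient of $z_N$ in $u_N$. The quantum Verma identities \cite[39.3.7]{Lu} say that the products of divided powers defining $z_N$ and $u_N$ are independent of the reduced expression.
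\end{proof}

For dominant $\gamma$ put $g_k=(\beta_k^\vee,\gamma)$ and $F_\gamma=F_{i_N}^{(g_N)}\cdots F_{i_1}^{(g_1)}$. No denominator of $R(\gamma+\rho)$ vanishes, since its arguments $g_k+1$ are positive.

\begin{lemma}\label{lem:proj}
If $M$ is a tensor product of irreducible modules and $\gamma$ is dominant, then $R(\gamma+\rho)=F_\gamma P$ on $M_\gamma$.
\end{lemma}
\begin{proof}
Let $u\in\Sing_\gamma M$. The vector $F_{i_{k-1}}^{(g_{k-1})}\cdots F_{i_1}^{(g_1)}u$ is extremal in $Uu$ and is killed by $E_{i_k}$. So only the term $j=0$ of \eqref{eq:R} acts at each step, and $R(\gamma+\rho)u=F_\gamma u$.

It remains to show that $R(\gamma+\rho)$ kills $(F_iM)_\gamma$ for each $i$. By Lemma \ref{lem:braid} we may assume $i_1=i$. Then the first operator applied is $R_i(m+1)$, where $m=(\alpha_i^\vee,\gamma)$. The space $(F_iM)_\gamma$ is spanned by vectors $F_i^{(k)}\eta$ with $k\ge1$ and $E_i\eta=0$. For these, the factor $j=1$ in Lemma \ref{lem:eigen} vanishes.
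\end{proof}

\begin{prop}\label{prop:key}
Let $\lambda$ and $\gamma=\lambda+\mu$ be dominant, and let $v\in V(\nu)_\mu$. Then
\[
T\,\pi P(v_\lambda\ot v)=R(\gamma+\rho)\,v.
\]
\end{prop}
\begin{proof}
Put $V=V(\nu)$, $z_0=v_\lambda$, and $z_k=v_{w_k\lambda}$ for $k\ge1$. Let $\pi_k:V(\lambda)\ot V\to V$ take the coefficient of $z_k$, so $\pi_0=\pi$. The $U_{i_k}$-module $Z_k=U_{i_k}z_{k-1}$ is irreducible of highest weight $l=(\beta_k^\vee,\lambda)$, and $F_{i_k}^{(l)}z_{k-1}=z_k$. The orthogonal projection $p_k:V(\lambda)\to Z_k$ is $U_{i_k}$-linear and preserves weights. Both $\pi_{k-1}$ and $\pi_k$ factor through $p_k\ot\id$.

First let $u_0=P(v_\lambda\ot v)$ and $u_k=F_{i_k}^{(g_k)}u_{k-1}$. Then $E_{i_k}u_{k-1}=0$. Lemma \ref{lem:rankone}(b), applied to $(p_k\ot\id)u_{k-1}$, gives $\pi_ku_k=T_{i_k}\pi_{k-1}u_{k-1}$. Hence
\[
\pi_NF_\gamma P(v_\lambda\ot v)=T\,\pi P(v_\lambda\ot v).
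\]

Next let $x_0=v_\lambda\ot v$ and $x_k=R_{i_k}(g_k+1)x_{k-1}$. The subspace $U^+z_k$ contains $U^+z_{k-1}$, and it is stable under $U_{i_k}$ because $F_{i_k}z_k=0$. By induction, $x_k\in U^+z_k\ot V$. Every weight of $U^+z_{k-1}$ is at least the weight of $z_{k-1}$, so
\[
(p_k\ot\id)x_{k-1}=z_{k-1}\ot\pi_{k-1}x_{k-1}.
\]
Lemma \ref{lem:rankone}(a) now gives $\pi_kx_k=R_{i_k}(g_k+1)\pi_{k-1}x_{k-1}$. Hence
\[
\pi_NR(\gamma+\rho)(v_\lambda\ot v)=R(\gamma+\rho)v.
\]
The two computations have the same left side, by Lemma \ref{lem:proj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
Write $\kappa=\kappa_{\lambda,\nu}^\mu$, and let $b,b'\in B_\lambda(\nu)_\mu$. We have $\langle v_\lambda\ot b,u_{b'}\rangle=q^{-h(\mu)}\delta_{bb'}$, so
\[
P(v_\lambda\ot b)=q^{-h(\mu)}\sum_{b'}(\kappa^{-1})_{bb'}\,u_{b'}.
\]
Apply $\sigma T\pi$. By Proposition \ref{prop:key} and Lemma \ref{lem:sigma},
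\[
\sigma R(\lambda+\mu+\rho)\,b=(-1)^{\hgt(\nu-\mu)}\sum_{b'}(\kappa^{-1})_{bb'}\,b'^{\,*}.
\]
Pairing with $b'$ under $S$ gives the formula. The last assertion holds because $b$ and $b'$ are bar-invariant, while $\sigma$, $R(\lambda+\mu+\rho)$ and $S$ commute with the bar involution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider $\Pi_\mu=\sum_{b,b'}\tau_{\lambda,\varpi}^\mu(b,b')\,\D({}^bLL)\circ{}^{b'}LL$. It kills the kernel of $C_{\uw}\ot\id$, and every summand of $V(\lambda)\ot V(\varpi)$ not isomorphic to $V(\lambda+\mu)$. By Lemma \ref{lem:LL} and Theorem \ref{thm:inverse}, it fixes each $u_b$ with $b\in B_\lambda(\varpi)_\mu$. So it is the orthogonal projection onto the $V(\lambda+\mu)$-isotypic part of $V(\lambda)\ot V(\varpi)$. Therefore $\sum_\mu\Pi_\mu=C_{\uw}\ot\id$ and $\Pi_\varpi=C_{\uw\varpi}$. Expanding the clasped ladders gives the stated identity.

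Every clasp on its right side has a dominant weight whose pairing with $\rho$ is less than $(\lambda+\varpi,\rho)$. So the identity determines all clasps recursively.
\end{proof}

\section{Determinant Formula}\label{sec:det}

\subsection{Formulas}

Fix dominant weights $\bl=(\lambda_1,\dots,\lambda_r)$ and $\gamma$. Put $M=\bigotimes_sV(\lambda_s)$ and $\Lambda=\bigotimes_s\Lambda(\lambda_s)$, and let
\[
I_\gamma=\{u\in\Sing_\gamma M:\langle u,\Lambda\rangle\subset\A\}.
\]
For any weight $\xi$, let $\chi(\xi)$ be given by Weyl's character formula, so that $\chi(w\cdot\xi)=(-1)^{\ell(w)}\chi(\xi)$. For arbitrary weights, let $c(\xi_1,\dots,\xi_r;\zeta)$ be the coefficient of $e^{\zeta+\rho}$ in $\chi(\xi_1)\cdots\chi(\xi_r)\sum_w(-1)^{\ell(w)}e^{w\rho}$. This is the tensor product multiplicity, extended so as to be alternating in each argument under the dot action. For $\alpha>0$ and $n\ge1$ define
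\begin{equation}\label{eq:e}
e(\alpha,n)=\sum_{s:\ n<(\alpha^\vee,\lambda_s+\rho)}c(\lambda_1,\dots,\lambda_s-n\alpha,\dots,\lambda_r;\gamma)
\;-\;c(\bl;\gamma+n\alpha)\;-\;\epsilon\,c(\bl;\gamma-n\alpha),
\end{equation}
where $\epsilon=1$ if $n>(\alpha^\vee,\gamma+\rho)$ and $\epsilon=0$ otherwise. Only finitely many of these integers are nonzero. Put
\[
\Theta(\bl;\gamma)=\prod_{\alpha>0}\prod_{n\ge1}[n]_\alpha^{\,e(\alpha,n)}.
\]

\begin{thm}\label{thm:det}
The $\A$-module $I_\gamma$ is free, and its Gram determinant is $\Theta(\bl;\gamma)$ up to a unit of $\A$.
\end{thm}

The proof is in Section \ref{sec:detproof}. The case $r=2$ gives the determinant of every local intersection form, without the hypothesis of Corollary \ref{cor:product}.

\begin{cor}\label{cor:detkappa}
For all dominant $\lambda$, $\nu$ and $\lambda+\mu$, we have $\det\kappa_{\lambda,\nu}^\mu=\Theta(\lambda,\nu;\lambda+\mu)$.
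\end{cor}
\begin{proof}
By Lemma \ref{lem:lead}(a), a singular vector $u$ of weight $\lambda+\mu$ lies in $I_{\lambda+\mu}$ exactly when $\langle\pi u,\Lambda(\nu)\rangle\subset\A$. So the $u_b$ form an $\A$-basis of $I_{\lambda+\mu}$, and the two sides agree up to $\pm q^k$. Both are positive, and both are bar-invariant by Theorem \ref{thm:inverse}.
\end{proof}

\begin{example}
For $\mathfrak{sl}_3$ take $\lambda=\varpi_1$, $\mu=0$, and $\nu=\theta$, the highest root. Only one of the two zero weight basis vectors lies in $B_\lambda(\nu)_0$. For $n\ge2$ the nonzero exponents are $e(\alpha_2,2)=e(\theta,4)=1$ and $e(\theta,3)=-1$, so $\kappa=[2][4]/[3]$. Theorem \ref{thm:inverse}, with $R(\lambda+\rho)=R_1(1)R_2(3)R_1(2)$, gives $\tau=[3]/([2][4])$, as it should.
\end{example}

\subsection{Verifying the roundness conjecture}

We need Lusztig's theory of based modules \cite[Chapter 27]{Lu}.
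\begin{itemize}
\item[(B5)] $M$ has a canonical basis, which is an $\A$-basis of $\Lambda$. It is fixed by an antilinear involution $\Psi_M$, and $\Psi_{M\ot M'}$ is $\Psi_M\ot\Psi_{M'}$ followed by the quasi-$R$-matrix. If $\Omega$ is an upward closed set of dominant weights, the sum $M[\Omega]$ of the corresponding isotypic components is spanned by part of this basis. If $\gamma$ is minimal in $\Omega$, then $M[\Omega]/M[\Omega\setminus\{\gamma\}]$, with its induced basis, is a direct sum of copies of $(V(\gamma),B(\gamma))$.
\end{itemize}
Taking for $\Omega$ all nonzero dominant weights gives a basis of the coinvariants $M/M[\Omega]$. Its dual is the \emph{dual canonical basis} of $\Hom(M,\triv)$. It is an $\A$-basis of the morphisms which map $\Lambda$ into $\A$.

The definition of $M_\theta$ in \cite{BW} involves isomorphisms $V(\lambda)^*\cong V(\lambda^*)$, where $\lambda^*=-w_0\lambda$. We normalize them by taking the evaluation $\mathrm{ev}_\lambda:V(\lambda^*)\ot V(\lambda)\to\triv$ to be the unique dual canonical basis element. Any other normalization respecting the lattices multiplies $\det M_\theta$ by a unit of $\A$.

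Now let $r=3$ and $M'=V(\lambda_3^*)\ot V(\lambda_2^*)\ot V(\lambda_1^*)$. Nesting the evaluations gives $\mathrm{ev}:M'\ot M\to\triv$. Let $\{f_k\}$ and $\{f'_l\}$ be the dual canonical bases of $\Hom(M,\triv)$ and $\Hom(M',\triv)$. The dual canonical invariants $x_l\in M$ are determined by $\mathrm{ev}(-\ot x_l)=f'_l$, and $M_\theta=(f_k(x_l))$.

\begin{proof}[Proof of Theorem \ref{thm:round}]
Let $v_{-\lambda}$ be the lowest vector of $B(\lambda^*)$, and put $a=\mathrm{ev}_\lambda(v_{-\lambda}\ot v_\lambda)$. The algebra $U_\A$ is preserved by the antipode and by taking adjoints. So for $x\in V(\lambda)$,
\[
\mathrm{ev}_\lambda(\Lambda(\lambda^*)\ot x)=\mathrm{ev}_\lambda(v_{-\lambda}\ot U_\A x)=a\langle v_\lambda,U_\A x\rangle=a\langle\Lambda(\lambda),x\rangle.
\]
Letting $x$ range over $\Lambda(\lambda)$ gives $\A=a\A$, so $a$ is a unit. Thus the lattice dual to $\Lambda(\lambda^*)$ under $\mathrm{ev}_\lambda$ equals the lattice dual to $\Lambda(\lambda)$ under $\langle\ ,\ \rangle$. It follows that $\{x_l\}$ is an $\A$-basis of $I_0$. Also $f_k=\langle x'_k,-\rangle$ for another $\A$-basis $\{x'_k\}$ of $I_0$. By Theorem \ref{thm:det}, $\det M_\theta=\pm q^t\,\Theta(\bl;0)$ for some integer $t$.

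For a morphism $f$ between tensor products of irreducible modules, put $\bar f=\Psi f\Psi$. This operation respects composition. It respects tensor products, because a tensor product of morphisms commutes with the quasi-$R$-matrix. It fixes $f_k$, $f'_l$ and each $\mathrm{ev}_\lambda$. Hence it fixes $\mathrm{ev}$, and hence each $x_l$, viewed as a morphism $\triv\to M$. So $M_\theta$ is bar-invariant, and $t=0$.
\end{proof}

\subsection{Proof of Determinant Formula}\label{sec:detproof}

Write the group $\Gamma=\mathbb{Q}(q)^\times/\A^\times$ additively, and let $\{n\}_\alpha\in\Gamma$ be the class of $[n]_\alpha$. For a free lattice $L$ with a nondegenerate form, let $|L|\in\Gamma$ be the class of its Gram determinant. If $L$ is graded by weights, put $d(L)=\sum_\xi|L_\xi|\,e^\xi$. Jantzen's formula reads
\begin{equation}\label{eq:J}
J(\lambda):=d(\Lambda(\lambda))=-\sum_{\alpha>0}\ \sum_{0<n<(\alpha^\vee,\lambda+\rho)}\{n\}_\alpha\,\chi(\lambda-n\alpha).
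\end{equation}
This is \cite[Corollary 4.2 and Theorem 4.6]{AK}, in the quantum version of \cite[Section 6]{AK}. There it is stated for the divisors, over $\mathbb{Q}[q,q^{-1}]$, of the cokernel of the map from the Weyl module to the dual Weyl module. That gives \eqref{eq:J} up to rational constants. The constants are trivial, because the quantum integers and, by (B2), the Gram determinants have leading coefficient $1$.

\begin{lemma}\label{lem:two}
The module $I_\gamma$ is free, and with sums over dominant $\gamma$,
\[
\sum_\gamma|I_\gamma|\,\chi(\gamma)=\sum_\gamma c(\bl;\gamma)J(\gamma)-\sum_{s=1}^rJ(\lambda_s)\prod_{t\ne s}\chi(\lambda_t).
\]
\end{lemma}
\begin{proof}
The formula for the determinant of a Kronecker product gives $d(\Lambda)=\sum_sJ(\lambda_s)\prod_{t\ne s}\chi(\lambda_t)$.

To compute $d(\Lambda)$ a second time, filter $M$ by submodules $M[\Omega]$, adding one isotypic component $M[\gamma]$ at each step. Distinct isotypic components are orthogonal, and $M[\gamma]$ is isometric to $V(\gamma)\ot\Sing_\gamma M$. By (B5), the orthogonal projection of $\Lambda\cap M[\Omega]$ to $M[\gamma]$ is $\Lambda(\gamma)\ot H_\gamma$ for a free lattice $H_\gamma\subset\Sing_\gamma M$. Since $M_\gamma\subset M[\Omega]$, we have $H_\gamma=P(\Lambda_\gamma)$.

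Replacing each canonical basis vector by its projection at the step where it first appears is a unitriangular change of basis. Therefore
\[
d(\Lambda)=\sum_\gamma d(\Lambda(\gamma)\ot H_\gamma)=\sum_\gamma\big(c(\bl;\gamma)J(\gamma)+|H_\gamma|\,\chi(\gamma)\big).
\]
Finally, $I_\gamma$ is the lattice dual to $H_\gamma$ in $\Sing_\gamma M$. So it is free, and $|I_\gamma|=-|H_\gamma|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
Take the coefficient of $\chi(\gamma)$ in Lemma \ref{lem:two}. By \eqref{eq:J}, the last sum there contributes the sum over $s$ in \eqref{eq:e}. The first sum contributes
\[
-\sum(-1)^{\ell(w)}c(\bl;\gamma')\,\{n\}_\alpha,
\]
taken over all $(\gamma',\alpha,n,w)$ with $\gamma'$ dominant, $\alpha>0$, $0<n<(\alpha^\vee,\gamma'+\rho)$ and $w\cdot(\gamma'-n\alpha)=\gamma$.

We reindex as in \cite[Section 4.9]{AK}. Put $\beta=w\alpha$. Then $w\cdot\gamma'=\gamma+n\beta$, so $(-1)^{\ell(w)}c(\bl;\gamma')=c(\bl;\gamma+n\beta)$. Also $(\alpha^\vee,\gamma'+\rho)=(\beta^\vee,\gamma+\rho)+2n$, so the inequalities become $n>\max(0,-(\beta^\vee,\gamma+\rho))$.

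Conversely, let a root $\beta$ and an integer $n$ satisfy this inequality. If $\gamma+\rho+n\beta$ is singular, then $c(\bl;\gamma+n\beta)=0$. Otherwise it determines $w$ and $\gamma'$, and $\alpha=w^{-1}\beta$ is positive because $(\alpha^\vee,\gamma'+\rho)>0$. So the contribution is
\[
-\sum_{\beta}\ \sum_{n>\max(0,-(\beta^\vee,\gamma+\rho))}c(\bl;\gamma+n\beta)\,\{n\}_\beta,
\]
with $\beta$ running over all roots. The positive roots give the second term of \eqref{eq:e}, and the negative roots give the third.
\end{proof}

\end{document}
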